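\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\dom}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\erf}{erf}

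\begin{document}

\title[The stochastic Signorini problem]{Optimal regularity for the stochastic Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal spatial regularity and the structure of the boundary reaction for semilinear stochastic heat equations with Signorini conditions on a flat boundary, in every dimension. The noise is H\"older continuous in space and does not vanish at the boundary. Solutions have modulus of continuity $\sqrt{8/\pi}\,\sigma_*\,r\log(1/r)$, where $\sigma_*$ is the largest noise intensity on the support of the reaction. The reaction is a singular measure. When it is non-zero, the contact set has measure zero and full dimension, and the second derivatives of the solution are not integrable. We recover the reaction as the almost sure limit of the occupation measure of $\{u\le\eps\}$, renormalised by $\sqrt{\log(1/\eps)}$, and show that the rescaled normal slope on this set has a Rayleigh law in the limit.
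\end{abstract}

\keywords{stochastic PDEs, Signorini problem, thin obstacle, modulus of continuity, reflection measure, log-correlated fields}
\subjclass[2020]{Primary: 60H15, Secondary: 35K85, 35B65, 35R35, 60G17}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge1$, $\T=\R^{d-1}/\mathbb Z^{d-1}$ and $\dom=\T\times(0,\infty)$, with points $\xi=(x,y)$. The subject of this paper is the stochastic Signorini problem
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
&du=\big(\Delta u+f(t,\xi,u)\big)\,dt+g(t,\xi,u)\cdot dw&&\text{in }(0,T)\times\dom,\\
&u\ge0,\qquad \eta:=-\partial_yu\ge0,\qquad u\,\eta=0&&\text{on }\Sigma,\\
&u(0)=u_0,
\end{aligned}\right.
\end{equation}
where $\Sigma=[0,T]\times\T$ is the lateral boundary $\{y=0\}$, $w$ is a sequence of independent Brownian motions, and $g$ takes values in $\ell^2$. The boundary acts as a semipermeable wall. It is insulating where $u>0$, and on the \emph{contact set} $Z=\Sigma\cap\{u=0\}$ it supplies the \emph{reaction} $\eta$ which keeps $u$ non-negative there. Hypotheses and the notion of solution are given in Section \ref{sec:stoch}.

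We address the two basic questions for an obstacle problem: how regular is $u$, and what do $Z$ and $\eta$ look like? We answer both when the noise acts at the boundary, that is, when the intensity $\sigma=\|g(\cdot,u)\|_{\ell^2}$ is bounded below on $\Sigma$.

\subsection{The deterministic problem}
For $g=0$, \eqref{eq:main} is one of the model variational inequalities of Duvaut and Lions \cite{DL}. Its solutions are $C^{1,1/2}$ in space up to the boundary, and no better in general. This was proved by Athanasopoulos and Caffarelli \cite{AC} in the stationary case and by Danielli, Garofalo, Petrosyan and To \cite{DGPT} in the parabolic case. In particular $\eta$ is a H\"older continuous function, and $Z$ has interior points whenever $\eta\ne0$. We refer to \cite{DGPT} for the earlier literature and for the theory of the free boundary.

\subsection{SPDEs with unilateral constraints}
Stochastic variational inequalities of parabolic type have been studied since the 1980s, see \cite{HP}. The abstract theories of Bensoussan and R\u{a}\c{s}canu \cite{BeR} and of Barbu and R\u{a}\c{s}canu \cite{BaR} give existence and uniqueness of generalised solutions in Hilbert spaces. More is known if the noise is compatible with the constraint. Barbu \cite{Bar} treats interior obstacles and Signorini conditions for linear multiplicative noise, which vanishes on the contact set, by passing to a random parabolic equation. For interior obstacles, bounds of Lewy--Stampacchia type on the reaction are obtained under a compatibility condition in \cite{STVZ}.

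Without compatibility one expects a loss of regularity, as in the Dirichlet problem \cite{Kry}. For reflection in the interior the reaction is then a measure \cite{NP,DP,DMZ}. In the case of space-time white noise, H\"older continuity is proved in \cite{DZh}, and Zambotti \cite{Zam} identified the reaction as a renormalised occupation density. For the Signorini problem with noise acting on the contact set, we know of no result giving the optimal regularity, or deciding whether $\eta$ is a function.

\subsection{New results}
Our main results are Theorems \ref{thm:reaction} and \ref{thm:modulus}. Together with their corollaries, they give the following.
\begin{itemize}
\item \emph{Exact modulus of continuity.} Almost surely,
\[
\lim_{r\downarrow0}\ \sup_{t\le T}\ \sup_{|\xi-\xi'|\le r}\frac{|u(t,\xi)-u(t,\xi')|}{r\log(1/r)}=\sqrt{\frac8\pi}\ \max_{\supp\eta}\sigma .
\]
The solution is Lipschitz continuous in the tangential directions.
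\item \emph{Occupation formula.} Almost surely, as measures on $\Sigma$,
\[
\eta=\lim_{\eps\downarrow0}\ \sigma\sqrt{\log(1/\eps)}\ \one_{\{u\le\eps\}}\,dt\,dx .
\]
On $\Sigma\cap\{u\le\eps\}$, the normal slope at scale $\eps$, divided by $\sigma\sqrt{\log(1/\eps)}$, is asymptotically Rayleigh distributed with mean one.
\item \emph{Singularity of the reaction.} The set $Z$ is Lebesgue null, so $u$ satisfies the homogeneous Neumann condition almost everywhere on $\Sigma$. If $\eta\neq0$, then $Z$ has full Hausdorff dimension and $\partial_y^2u$ is not integrable near $\Sigma$.
\end{itemize}
These statements appear to be new even for $d=1$ and smooth additive noise driven by one Brownian motion. We only treat the Laplacian and a flat boundary.

\subsection{The method and related ideas}
As in Nualart and Pardoux \cite{NP}, we subtract the solution $z$ of an unconstrained equation and study the remainder path by path. The remainder solves a deterministic Signorini problem whose obstacle $-z$ is Brownian in time. This regularity is critical for the Dirichlet-to-Neumann operator, which has order $\frac12$ in time and maps $z$ to a log-correlated field.

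Let $X_j$ be the average of $\eta$ at scale $e^{-j}$ near a fixed point. We show that $X_j$ behaves like a Brownian motion in the variable $j$, absorbed at zero. Such a picture was proposed on physical grounds by Persson \cite{Per} for the pressure between rough elastic bodies. The description of boundary behaviour by a random walk in the logarithm of the scale goes back to Makarov \cite{Mak}. We first bound $X_j$ from above by an absorbed Brownian motion, using a version of the Lewy--Stampacchia inequality \cite{LS} which is localised in scale. The two processes have asymptotically the same mean, so the bound is asymptotically an equality. The modulus of continuity is attained at exceptional points, which we construct separately using the maximum of log-correlated fields \cite{DRZ}.

\subsubsection*{Notation}
Points of $\Sigma$ are written $\zeta=(t,x)$, and $\rho(\zeta,\zeta')=|t-t'|^{1/2}+|x-x'|$. If $d=1$, then $\T$ is a point. Functions on $\Sigma$ are extended to negative times by their value at $t=0$, and measures are extended by zero. We put
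\[
Q_j(\zeta)=\{\zeta'\in(-\infty,T]\times\T:\rho(\zeta,\zeta')\le e^{-j}\},\qquad \chi(s)=\sqrt{s\log(e+1/s)},
\]
and $c_*=\sqrt{8/\pi}$. Scale indices such as $j$ are real unless stated otherwise. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. Constants $C$ are deterministic, may depend on $d$, $T$ and the data, and may change at each occurrence.

\section{Preliminaries}

\subsection{Boundary potentials}
Let $\gamma_s$ be the heat kernel of $\T$. For a function $k$ on $(0,\infty)$ and a function or measure $\mu$ on $(-\infty,T]\times\T$, put
\[
(k\star\mu)(t,x)=\int_{\{s<t\}}k(t-s)\gamma_{t-s}(x-x')\,\mu(ds,dx').
\]
Then $k\star(k'\star\mu)=(k*k')\star\mu$. The kernels
\[
\iota(s)=(\pi s)^{-1/2},\qquad p_y(s)=\frac{y}{2\sqrt\pi}\,s^{-3/2}e^{-y^2/4s}
\]
have Laplace transforms $\lambda^{-1/2}$ and $e^{-y\sqrt\lambda}$. We write $I\mu=\iota\star\mu$ and $P_y\mu=p_y\star\mu$, with $P_0$ the identity. The operators $P_y$ form a Markov semigroup which commutes with $I$. The single layer potential of a positive measure $\eta$ is
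\[
V\eta(\cdot,y)=P_{|y|}I\eta=\big(\iota(s)e^{-y^2/4s}\big)\star\eta,\qquad y\in\R .
\]
It satisfies $(\partial_t-\Delta)V\eta=2\eta\otimes\delta_0$ in the sense of distributions, and $-\partial_yV\eta=P_y\eta$ for $y>0$.

A finite positive measure $\eta$ on $[0,T)\times\T$ is called \emph{regular} if $I\eta\in C(\Sigma)$. In that case $V\eta$ is bounded and continuous for $t\le T$. Measures with bounded density are regular. Supports are taken in $\Sigma$.

\begin{lemma}\label{lem:potential}
Let $\eta$ and $\eta'$ be regular.
\begin{enumerate}[(1)]
\item For $t\le T$ and $h>0$ one has $\eta([t-h,t)\times\T)\le\sqrt{\pi h}\,\|I\eta\|_\infty$.
\item If $c\ge0$ and $I\eta\le I\eta'+c$ on $\supp\eta$, then $I\eta\le I\eta'+c$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), integrate $I\eta(t,\cdot)$ over $\T$. For (2), note that $V\eta-V\eta'$ is subcaloric outside $\supp\eta\times\{0\}$. For $\delta>0$, the function $(V\eta-V\eta'-c-\delta)^+$ vanishes near this set and at $t=0$. It is therefore a bounded continuous subsolution on $(0,T)\times\T\times\R$ with zero initial value, and so it vanishes.
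\end{proof}

\subsection{A log-correlated field}
Let $b$ be a continuous function of time, constant for negative times. For $j\ge0$ define
\[
\Gamma_jb(t)=e^j\int_0^\infty p_{e^{-j}}(s)\big(b(t-s)-b(t)\big)\,ds .
\]
If $b$ is a continuous square integrable martingale, the stochastic Fubini theorem gives
\begin{equation}\label{eq:Gamma}
\Gamma_jb(t)=-\int_0^tq_j(t-r)\,db(r),\qquad q_j(s)=e^j\erf\Big(\frac{e^{-j}}{2\sqrt s}\Big).
\end{equation}
The kernel $q_j$ increases with $j$, and
\begin{equation}\label{eq:q}
0\le q_j(s)\le\min\{e^j,\iota(s)\},\qquad \iota(s)-q_j(s)\le Ce^{-2j}s^{-3/2}.
\end{equation}

We use the following special case of \cite[Theorem 1.2]{DRZ}. Let $(\varphi_{N,a})_{a=1}^N$ be centred Gaussian vectors such that $\E\varphi_{N,a}\varphi_{N,b}-\log\big(N/(1\vee|a-b|)\big)$ is bounded uniformly in $N,a,b$. Then $\max_a\varphi_{N,a}/\log N\to\sqrt2$ in probability.

\begin{lemma}\label{lem:thick}
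Let $W$ be a standard Brownian motion and $\delta>0$. With probability tending to one as the integer $L$ tends to infinity, there is $\vartheta\in[\frac12,1]$ such that
\[
\Gamma_LW(\vartheta)\ge(c_*-\delta)L,\qquad \Gamma_iW(\vartheta)\ge-\delta L\quad(i=0,\dots,L).
\]
\end{lemma}

\begin{proof}
Let $\vartheta,\vartheta+h\in[\frac12,1]$ with $h\ge0$, and put $h'=h\vee e^{-2L}$. Splitting the integral at $h'$ and using \eqref{eq:q}, we find
\[
\E\big[\Gamma_LW(\vartheta)\Gamma_LW(\vartheta+h)\big]=\int_0^\vartheta q_L(s)q_L(s+h)\,ds=\frac1\pi\log\frac1{h'}+O(1).
\]
Take $\lfloor e^{2L}\rfloor$ equally spaced points in $[\frac12,1]$. By the quoted result, with probability tending to one, $\Gamma_LW\ge(c_*-\delta/2)L$ at one of them.

Since $0\le q_i\le q_L$, the variance of $\Gamma_LW(\vartheta)-\Gamma_iW(\vartheta)$ is at most $\frac2\pi L+C$. As $\pi c_*^2/4=2$, a union bound shows that, with probability tending to one, this difference is at most $(c_*+\delta/2)L$ for all grid points and all $i$.
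\end{proof}

\section{The deterministic problem with a rough obstacle}\label{sec:det}

Nothing in this section is random. Given $z\in C(\Sigma)$ with $z(0,\cdot)\ge0$, we look for a regular measure $\eta$ such that
\begin{equation}\label{eq:det}
v:=z+I\eta\ge0,\qquad\int_\Sigma v\,d\eta=0 .
\end{equation}
We write $\phi=I\eta$ throughout. After solving \eqref{eq:det}, we introduce the normal difference quotients and estimate them.

\subsection{Existence and stability}
The next result is the boundary counterpart of the contraction estimate in \cite{NP}.

\begin{proposition}\label{prop:det}
Problem \eqref{eq:det} has a unique solution. If $\phi'$ corresponds to $z'$, then for all $t\le T$
\begin{equation}\label{eq:contraction}
\sup_{[0,t]\times\T}|\phi-\phi'|\le\sup_{[0,t]\times\T}|z-z'|.
\end{equation}
Moreover $\|\phi\|_\infty\le\|z\|_\infty$, and for $h\ge0$ and $a\in\T$
\begin{equation}\label{eq:translate}
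\|\phi(\cdot-h,\cdot+a)-\phi\|_\infty\le\|z(\cdot-h,\cdot+a)-z\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
On $\supp\eta$ we have $\phi=-z\le\phi'+|z-z'|$. So \eqref{eq:contraction} follows from Lemma \ref{lem:potential}(2), applied on $[0,t]$. Since $\phi$ determines $V\eta$ and hence $\eta$, the solution is unique. The last two estimates follow by taking for $z'$ the zero function and a translate of $z$.

For existence, let $\nu>0$ and solve $\eta_\nu=\nu(z+I\eta_\nu)^-$ in $C(\Sigma)$ by Picard iteration. Where $\eta_\nu>\eta_\nu'$ we have $z+I\eta_\nu<z'+I\eta'_\nu$. Applying Lemma \ref{lem:potential}(2) to the measures $(\eta_\nu-\eta'_\nu)^\pm$ shows that the three estimates also hold for $I\eta_\nu$. Thus the functions $I\eta_\nu$ are uniformly bounded and equicontinuous, and Lemma \ref{lem:potential}(1) holds uniformly in $\nu$.

Along a sequence $\nu\to\infty$, $I\eta_\nu$ converges uniformly to some $\phi$, and $\eta_\nu$ converges weakly to a measure $\eta$ which does not charge $\{t=T\}$. The kernel of $P_yI$ is bounded and continuous, so $P_yI\eta=P_y\phi$. Letting $y\downarrow0$ gives $I\eta=\phi$ everywhere, by monotone convergence. Finally, \eqref{eq:det} follows from $\int(z+I\eta_\nu)^-d\zeta\le C\|z\|_\infty/\nu$ and $\int(z+I\eta_\nu)\eta_\nu\,d\zeta\le0$.
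\end{proof}

\subsection{Normal difference quotients}
For $j\ge0$ set
\[
X_j=e^j(\phi-P_{e^{-j}}\phi),\qquad G_j=e^j(P_{e^{-j}}z-z),\qquad A_j=e^jP_{e^{-j}}v .
\]
Since $\phi=v-z$,
\begin{equation}\label{eq:identity}
X_j=G_j+e^jv-A_j .
\end{equation}
We have $X_j=k_j\star\eta\ge0$, where $k_j(s)=e^j\iota(s)(1-e^{-e^{-2j}/4s})$ is a probability density with
\begin{equation}\label{eq:k}
k_j(s)\le\min\{e^j\iota(s),\tfrac12e^{-j}|\iota'(s)|\}.
\end{equation}
For Lipschitz $\psi$ it follows that
\begin{equation}\label{eq:approx}
\Big|\int_\Sigma\psi X_j\,d\zeta-\int_\Sigma\psi\,d\eta\Big|\le C_\psi\|z\|_\infty e^{-j/2}.
\end{equation}
Indeed, the variation of $\psi$ is controlled by $\int k_j(s)s^{1/4}ds=Ce^{-j/2}$, and the mass moved beyond time $T$ is at most $Ce^{-j}\int\iota(T-t)\,d\eta\le Ce^{-j}\|\phi\|_\infty$.

To compare two scales $i\le j$ we use the kernel
\begin{equation}\label{eq:kappa}
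\begin{aligned}
\kappa_{i,j}(s)&=e^jp_{e^{-j}}(s)-e^ip_{e^{-i}}(s)=\frac{s^{-3/2}}{2\sqrt\pi}\big(e^{-e^{-2j}/4s}-e^{-e^{-2i}/4s}\big),\\
0&\le\kappa_{i,j}(s)\le C\min\{e^{3j},e^{-2i}s^{-5/2}\}.
\end{aligned}
\end{equation}
With $D_s\phi(t,x)=\phi(t,x)-(\gamma_s*\phi(t-s,\cdot))(x)$ we have
\begin{equation}\label{eq:twoscales}
X_j-X_i=\int_0^\infty\kappa_{i,j}(s)D_s\phi\,ds,\qquad A_j-A_i=\kappa_{i,j}\star v\ge0 .
\end{equation}
Combining $A_j\ge A_i\ge0$ with \eqref{eq:identity} gives the Lewy--Stampacchia type bounds
\begin{equation}\label{eq:LS}
0\le X_j\le G_j+e^jv,\qquad X_j\le X_i+G_j-G_i+e^jv\qquad(i\le j).
\end{equation}

\subsection{Barrier estimates}
In this subsection we suppose that, for some $K\ge1$,
\begin{equation}\label{eq:zmod}
|z|\le K,\qquad|z(\zeta)-z(\zeta')|\le K\big(|x-x'|+\chi(|t-t'|)\big).
\end{equation}
By Proposition \ref{prop:det}, the same bounds hold for $\phi$, and for $v$ with $2K$ in place of $K$. In particular $|D_s\phi|\le CK\chi(s)$. Using \eqref{eq:kappa} and \eqref{eq:twoscales} to change the scale, and translation invariance to change the point, we obtain
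\begin{equation}\label{eq:Bloch}
|X_{j'}(\zeta')-X_j(\zeta)|\le CK\sqrt{j+1}\qquad\text{for }|j'-j|\le1,\ \zeta'\in Q_j(\zeta).
\end{equation}
Consequently $X_j\le CK(j+1)^{3/2}$.

\begin{lemma}\label{lem:barrier}
Assume \eqref{eq:zmod}.
\begin{enumerate}[(1)]
\item For $s<t\le T$ and $x\in\T$,
\[
\phi(t,x)\le\max\Big\{\phi(s,x),\ \max_{r\in[s,t]}\big(-z(r,x)\big)\Big\}+CK\sqrt{t-s}.
\]
\item There is a constant $C_1$ such that $X_j(\zeta)\ge C_1K\sqrt{j+1}$ implies $v(\zeta)\le CK\sqrt{j+1}\,e^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard all functions as periodic in $x\in\R^{d-1}$. Outside $\supp\eta$ the function $\phi$ is smooth, and by \eqref{eq:k}, for every $j$,
\begin{equation}\label{eq:subcaloric}
(\partial_t-\Delta_x)\phi=\iota'\star\eta\le-2e^jX_j\le0 .
\end{equation}

(1): Let $M$ be the maximum in the statement and $h=t-s$. We have $\phi(r,x')\le M+K|x'-x|$ if $r=s$, and also if $(r,x')\in\supp\eta$ with $r\in[s,t]$. This bound is dominated by the caloric function
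\[
M+K\sqrt h+Kh^{-1/2}\big(|x'-x|^2+2(d-1)(r-s)\big).
\]
The claim follows from the maximum principle.

(2): By \eqref{eq:zmod} it suffices to show that $Q_j(\zeta)$ meets $\supp\eta$. Suppose it does not, and let $M$ be the minimum of $X_j$ on $Q_j(\zeta)$. Put $q(t',x')=|x'-x|^2+t-t'$. By \eqref{eq:subcaloric}, $\phi-e^jMq/d$ is subcaloric on the set $\{t'\le t,\ q\le e^{-2j}/4\}\subseteq Q_j(\zeta)$. Hence
\[
\phi(\zeta)\le\max_{Q_j(\zeta)}\phi-\frac{Me^{-j}}{4d},
\]
and so $M\le CK\sqrt{j+1}$. For large $C_1$ this contradicts \eqref{eq:Bloch}.
\end{proof}

Where the reaction is large, the second inequality in \eqref{eq:LS} has an approximate converse.

\begin{lemma}\label{lem:track}
Assume \eqref{eq:zmod}, and let $n$ be large enough depending on $K$. If $\sqrt n\le j\le n$ and $X_j(\zeta)\ge n^{2/3}$, then
\[
X_{j+1}(\zeta)-X_j(\zeta)\ge G_{j+1}(\zeta)-G_j(\zeta)-1/n .
\]
\end{lemma}

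\begin{proof}
Let $l=\lceil2\log n\rceil$ and $\zeta'\in Q_{j-l}(\zeta)$. We use \eqref{eq:Bloch} to pass from scale $j$ to $j-l$, then from $\zeta$ to $\zeta'$, and then to scale $j+l$. This gives $X_{j+l}(\zeta')\ge n^{2/3}-CKl\sqrt n$. By Lemma \ref{lem:barrier}(2), $v\le CK\sqrt n\,e^{-j-l}$ on $Q_{j-l}(\zeta)$. Outside this set, \eqref{eq:zmod} now gives $v\le CK\sqrt n\,\rho(\zeta,\cdot)$. So everywhere
\[
v\le CK\sqrt n\,e^{-l}\big(e^{-j}+e^j\rho(\zeta,\cdot)^2\big).
\]
By \eqref{eq:kappa}, $\int\kappa_{j,j+1}(s)(e^{-j}+e^js)\,ds\le C$. Thus $(A_{j+1}-A_j)(\zeta)\le CK\sqrt n\,e^{-l}\le1/n$, and we conclude by \eqref{eq:identity}.
\end{proof}

\section{The stochastic problem}\label{sec:stoch}

We now give a meaning to \eqref{eq:main} and verify that Section \ref{sec:det} applies to its paths. The Brownian motions are defined with respect to a filtration $(\F_t)$ satisfying the usual conditions.

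\subsection{Hypotheses and well-posedness}

\begin{assumption}\label{ass}\
\begin{enumerate}[(1)]
\item The functions $f$ and $g$ are defined on $\Omega\times[0,T]\times\overline\dom\times\R$, with values in $\R$ and $\ell^2$. They are progressively measurable, bounded, and Lipschitz in the last variable. For some $\alpha\in(0,\frac12]$, $g$ is $\frac\alpha2$-H\"older in $t$ and $\alpha$-H\"older in $\xi$. All these bounds are uniform and deterministic.
\item The initial value $u_0\in C^2(\overline\dom)$ is deterministic, and $u_0\ge0$ and $\partial_yu_0=0$ at $y=0$.
\item There is $y_0>0$ such that $f$, $g$ and $u_0$ vanish for $y\ge y_0$.
\item There is $\sigma_0>0$ such that $\|g(t,(x,0),r)\|_{\ell^2}\ge\sigma_0$ for all $t$, $x$ and $r\ge0$.
\end{enumerate}
\end{assumption}

This assumption is in force from now on. Functions on $\dom$ are extended evenly in $y$, so that the heat semigroup of $\T\times\R$ acts as the Neumann semigroup of $\dom$.

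\begin{definition}
A solution of \eqref{eq:main} consists of an adapted field $u$ with bounded continuous paths and an adapted regular measure $\eta$ such that, almost surely, $u\ge0$ on $\Sigma$, $\int_\Sigma u\,d\eta=0$, and $u=z+V\eta$, where
\[
z(t)=e^{t\Delta}u_0+\int_0^te^{(t-r)\Delta}f(r,\cdot,u(r))\,dr+\int_0^te^{(t-r)\Delta}g(r,\cdot,u(r))\cdot dw_r .
\]
\end{definition}

\begin{proposition}
Problem \eqref{eq:main} has a unique solution.
\end{proposition}

\begin{proof}
We follow the fixed point argument used for interior reflection in \cite{XZ}. Given $u$, define $z$ as above, let $\eta$ solve \eqref{eq:det} for $z|_\Sigma$, and put $\mathcal Tu=z+V\eta$. By \eqref{eq:contraction}, $\mathcal Tu$ and $\eta$ are adapted. For large $p$, \eqref{eq:contraction}, the factorisation method \cite{DPZ} in $L^p(\T\times\R)$ and Assumption \ref{ass}(1),(3) give $\E\sup|\mathcal Tu|^p\le C$ and
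\[
\E\sup_{s\le t}\|\mathcal Tu(s)-\mathcal Tu'(s)\|_\infty^p\le C\int_0^t\E\|u(s)-u'(s)\|_\infty^p\,ds .
\]
Picard iteration and Gronwall's lemma finish the proof.
\end{proof}

We apply the notation of Section \ref{sec:det} to $z|_\Sigma$. Thus $v=u|_\Sigma$ and $Z=\{v=0\}$. We also put $\bar g(t,\xi)=g(t,\xi,u(t,\xi))$ and, on $\Sigma$,
\[
\sigma(t,x)=\|\bar g(t,x)\|_{\ell^2}\in[\sigma_0,\sigma_1],\qquad B(t,x)=\int_0^t\bar g(r,x)\cdot dw_r,
\]
where $\sigma_1$ is the bound on $g$.

\subsection{Estimates for the unconstrained part}

\begin{lemma}\label{lem:linear}
Let $\beta=\alpha/2$. There is a random variable $K\ge1$, with finite moments of all orders, such that almost surely:
\begin{enumerate}[(1)]
\item $\|\bar g(\zeta)-\bar g(\zeta')\|_{\ell^2}\le K\rho(\zeta,\zeta')^\beta$ on $\Sigma$;
\item $\|z(t)\|_{C^{1,\beta}(\overline\dom)}\le K$ for all $t$, and $\partial_yz=0$ on $\Sigma$;
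\item $|(z-B)(t,x)-(z-B)(s,x)|\le K|t-s|^{(1+\beta)/2}$ on $\Sigma$;
\item estimate \eqref{eq:zmod} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
All H\"older norms in this proof have finite moments of all orders. Since $f$ and $g$ are bounded, the Burkholder--Davis--Gundy (BDG) inequality and Kolmogorov's criterion show that $z$ is $\frac12$-H\"older in the parabolic distance on $\{y\le y_0\}$. The same holds for $V\eta$, by \eqref{eq:translate} and $\int p_y(s)s^{1/4}ds=Cy^{1/2}$. Hence $\bar g$ is $\alpha$-H\"older in the parabolic distance, which gives (1).

For $\varphi\in C^\alpha(\T\times\R;\ell^2)$ and $k\ge1$ one has
\[
\|e^{r\Delta}\varphi-\varphi\|_\infty\le Cr^{\alpha/2}[\varphi]_\alpha,\qquad\|\nabla^ke^{r\Delta}\varphi\|_\infty\le Cr^{(\alpha-k)/2}[\varphi]_\alpha .
\]
Inserting these bounds in the BDG inequality yields, for all finite $p$,
\begin{align*}
\|\nabla z(t,\xi)-\nabla z(t',\xi')\|_p&\le C_p\big(|t-t'|^{\alpha/2}+|\xi-\xi'|^\alpha\big),\\
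\|(z-B)(t,x)-(z-B)(t',x')\|_p&\le C_p\big(|t-t'|^{(1+\alpha)/2}+|x-x'|^\alpha\big).
\end{align*}
The terms containing $u_0$ and $f$ satisfy these estimates pathwise. Kolmogorov's criterion gives (3), and (2) for $y\le y_0+2$. On $\{y>y_0\}$ the function $z$ is bounded and caloric with zero initial value, so the remaining part of (2) follows from the maximum principle and interior estimates. Since $z$ is even in $y$, $\partial_yz=0$ on $\Sigma$.

For (4) it remains to estimate the time increments of $B$. Since $\bar g$ is bounded,
\[
\P\big(|B(t,x)-B(s,x)|>\lambda|t-s|^{1/2}\big)\le2e^{-\lambda^2/2\sigma_1^2}.
\]
For $j\in\N$ take a grid in $\Sigma$ of mesh $2^{-aj}$, with $a$ a large constant. Consider the quotients $|B(t,x)-B(s,x)|/\sqrt{j2^{-j}}$ for grid points with $|t-s|\le2^{1-j}$. By a union bound, their supremum over all such points and all $j$ has Gaussian tails. As $B$ is H\"older continuous and $a$ is large, the estimate extends to arbitrary points.
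\end{proof}

By Lemma \ref{lem:linear}(2), $X_j$ is essentially the normal slope of $u$:
\begin{equation}\label{eq:slope}
\big|e^j\big(u(\zeta,0)-u(\zeta,e^{-j})\big)-X_j(\zeta)\big|\le Ke^{-\beta j}.
\end{equation}
For fixed $\zeta=(t,x)\in\Sigma$ we write $t_j=t-e^{-2j}$ and introduce the martingale
\[
M_s=-\int_0^{s\vee0}\iota(t-r)\,\bar g(r,x)\cdot dw_r,\qquad s<t .
\]
Below, $\Gamma_j$ acts on the time variable with $x$ fixed.

\begin{lemma}\label{lem:G}
Almost surely $|G_j-\Gamma_jz|+|G_j-\Gamma_jB|\le CK$ on $\Sigma$ for all $j\ge0$. Moreover, for all $\zeta\in\Sigma$, $j\ge0$ and $p<\infty$,
\[
\|G_j(\zeta)-M_{t_j}\|_p+\big\|\big(X_{j+1}(\zeta)-X_j(\zeta)\big)^+\big\|_p\le C_p .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:linear}, both $\gamma_s*z-z$ and the increment of $z-B$ over a time interval of length $s$ are bounded by $CK\min\{1,s^{(1+\beta)/2}\}$. Since $e^jp_{e^{-j}}(s)\le s^{-3/2}$, the first assertion follows. By \eqref{eq:q}, $\int_0^\infty|q_j(s)-\iota(s)\one_{\{s\ge e^{-2j}\}}|^2ds\le C$. So \eqref{eq:Gamma} and the BDG inequality give the bound on $G_j-M_{t_j}$.

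Lemma \ref{lem:barrier}(1) and $\phi\ge-z$ imply
\[
D_s\phi(t,x)\le\max_{r\in[t-s,t]}\big(z(t-s,x)-z(r,x)\big)+CK\sqrt s .
\]
By Lemma \ref{lem:linear}(3) and the BDG inequality, $\|(D_s\phi(\zeta))^+\|_p\le C_p\sqrt s$. Now use \eqref{eq:twoscales} and $\int\kappa_{j,j+1}(s)\sqrt s\,ds\le C$.
\end{proof}

\begin{remark}
If $u_0(x_0,0)=0$ for some $x_0$, then $\eta\ne0$ almost surely. Indeed, $z(t,x_0)=B(t,x_0)+o(\sqrt t)$ takes negative values for arbitrarily small $t$, by the law of the iterated logarithm.
\end{remark}

\section{The reaction measure}

In this section we recover $\eta$ from the set on which $u|_\Sigma$ is small. For $\eps\in(0,1)$ define on $\Sigma$
\[
\eta^\eps(d\zeta)=\sigma(\zeta)\sqrt{\log(1/\eps)}\,\one_{\{u(\zeta,0)\le\eps\}}\,d\zeta,\qquad
R^\eps(\zeta)=\frac{u(\zeta,0)-u(\zeta,\eps)}{\eps\,\sigma(\zeta)\sqrt{\log(1/\eps)}} .
\]

\begin{theorem}\label{thm:reaction}
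Suppose Assumption \ref{ass} holds. Almost surely, $\eta^\eps\to\eta$ weakly on $\Sigma$ as $\eps\downarrow0$. Moreover, let $\psi:\Sigma\to\R$ and $\Phi:\R\to\R$ be bounded and Lipschitz, and put
\[
\overline\Phi=\int_0^\infty\Phi(r)\,\frac\pi2\,re^{-\pi r^2/4}\,dr .
\]
Then for all small $\eps$,
\begin{equation}\label{eq:rate}
\E\Big|\int_\Sigma\psi\,\Phi(R^\eps)\,d\eta^\eps-\overline\Phi\int_\Sigma\psi\,d\eta\Big|\le C_{\psi,\Phi}\big(\log(1/\eps)\big)^{-1/24}.
\end{equation}
\end{theorem}

\begin{proof}
Let $n=\log(1/\eps)$ be large, and set
\[
m=n^{1/4},\qquad\ell=n^{1/32},\qquad\theta=\ell^2/\sqrt m=n^{-1/16},\qquad n'=n+\lceil3\log n\rceil .
\]
Choose $m'\in[m+10\log n,\,m+10\log n+1)$ such that $n-m'$ is an integer.

We work on $\Omega\times\Sigma$ with the measure $\mu=\P\otimes d\zeta$, using jointly measurable versions of the stochastic integrals. A set is called \emph{negligible} if its measure is $O(n^{-10})$. The sets $\{K>n\}$ and $\{t<e^{-m}\}$ are negligible. We will often use the following consequence of Markov's inequality. If $O(n)$ random variables have $L^p$-norms $O_p(\log n)$ for every $p$, uniformly in $\zeta$, then outside a negligible set they are all bounded by $\ell/100$. Let
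\[
\cE=\{v\le e^{-n}\}\subseteq\Omega\times\Sigma .
\]

\emph{Step 1: An absorbed Brownian motion.}
Fix $\zeta=(t,x)$ with $t\ge e^{-m}$, and let $\mathcal G=\F_{t_{m'}}$. The event
\[
\cH=\Big\{\inf_{s\le t_{m'}}M_s\ge-\ell\Big\}
\]
belongs to $\mathcal G$. The quadratic variation of $M$ at time $t_{m'}$ is at least $\sigma_0^2m/\pi$. By a time change and the reflection principle,
\begin{equation}\label{eq:H}
\P(\cH)\le C\ell/\sqrt m .
\end{equation}
The variable $\widehat X=\big((k_m\one_{(e^{-2m'},\infty)})\star\eta\big)(\zeta)$ is $\mathcal G$-measurable, and $0\le\widehat X\le X_m$. Since $\eta(\Sigma)\le CK$, \eqref{eq:k} gives
\begin{equation}\label{eq:Xhat}
\int(X_m-\widehat X)\,d\mu\le Ce^{m-m'}\le Cn^{-10}.
\end{equation}
Freezing the noise coefficient at time $t_{m'}$, put $\hat\sigma=\sigma(t_{m'},x)$ and
\[
W_j=-\int_{t_{m'}}^{t_j}\iota(t-r)\,\bar g(t_{m'},x)\cdot dw_r,\qquad j\ge m' .
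\]
Conditionally on $\mathcal G$, this is a Brownian motion in $j$ with variance $\frac2\pi\hat\sigma^2(j-m')$. Let $(N_j)_{j\ge m'}$ be the process $\widehat X+\ell\one_\cH+W_j$, stopped when it first equals zero. For $t<e^{-m}$ put $N=0$. Let $\cS=\{N_n>0\}$. By \eqref{eq:H} and \eqref{eq:Xhat},
\begin{equation}\label{eq:start}
\int|N_{m'}-X_m|\,d\mu\le C\theta .
\end{equation}

Put $b=\hat\sigma\sqrt{n-m'}$ and $a=N_{m'}/b$. By the reflection principle, the conditional density of $N_n/b$ on $(0,\infty)$ is
\begin{equation}\label{eq:density}
\tfrac12\big(e^{-\pi(r-a)^2/4}-e^{-\pi(r+a)^2/4}\big).
\end{equation}
This function is at most $\frac\pi2ar$, its integral is at most $a$, and its distance from $a\frac\pi2re^{-\pi r^2/4}$ in $L^1(0,\infty)$ is at most $Ca^2$. In particular, for $\lambda>0$,
\begin{equation}\label{eq:small}
\mu(\cS)\le Cn^{-1/2},\qquad\mu\big(0<N_n\le\lambda\sqrt n\big)\le C\lambda^2n^{-1/2}.
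\end{equation}

\emph{Step 2: Domination.}
We claim that there is a set $\cE'\subseteq\cE\cap\cS\cap\{K\le n\}$ such that $\cE\setminus\cE'$ is negligible and
\begin{equation}\label{eq:domination}
X_{n'}\le N_n,\qquad X_{n'}-\ell\le X_n\le N_n\qquad\text{on }\cE' .
\end{equation}
On $\cE$, the first inequality in \eqref{eq:LS} gives $G_j\ge-1$ for all $j\le n$. The oscillations of $M$ on the intervals $[t_j,t_{j+1}]$ and $(-\infty,t_0]$ are bounded in every $L^p$. By Lemma \ref{lem:G}, $\cE\setminus\cH$ is therefore negligible.

For $m'\le j\le n$, Lemmas \ref{lem:G} and \ref{lem:linear}(1) give
\[
\|G_j-G_m-W_j\|_p\le C_p\big(\sqrt{\log n}+e^{-\beta m}\sqrt n\big)\le C_p\log n .
\]
Combine this with \eqref{eq:Xhat} and the second inequality in \eqref{eq:LS} for $i=m$. On $\cE$, outside a negligible set, we get
\[
0\le X_j\le\widehat X+W_j+\ell/4\qquad(j=m',m'+1,\dots,n).
\]
After removing a further negligible set, $\cH$ holds, $W$ oscillates by at most $\ell/4$ between consecutive indices, and $X_{n'}\le X_n+\ell/4$ by Lemma \ref{lem:G}. Then $N$ is not absorbed up to $j=n$, and \eqref{eq:domination} follows.

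\emph{Step 3: Conservation of mass.}
Let $r=e^{-n}n^{-2}$. If $K\le n$, then \eqref{eq:zmod} gives $v\le e^{-n}$ within distance $r$ of $\supp\eta$. By \eqref{eq:k}, the mass of the kernel $k_{n'}(s)\gamma_s(x)$ at distance greater than $r$ from the origin is at most
\[
C\int_0^\infty k_{n'}(s)\min\{1,s/r^2\}\,ds\le Ce^{-n'}/r\le C/n .
\]
Together with \eqref{eq:approx} and $\|X_{n'}\|_{L^2(\mu)}\le Cn^{3/2}$, this yields
\[
\int_{\cE'}X_{n'}\,d\mu\ge\E\,\eta(\Sigma)-C/n .
\]
On the other hand, $N$ is a martingale, so by \eqref{eq:start}
\[
\int N_n\,d\mu=\int N_{m'}\,d\mu\le\E\,\eta(\Sigma)+C\theta .
\]
Subtracting, we obtain
\begin{equation}\label{eq:balance}
\int_{\cE'}(N_n-X_{n'})\,d\mu+\int_{\cS\setminus\cE'}N_n\,d\mu\le C\theta,
\end{equation}
and both integrands are non-negative. From \eqref{eq:small} with $\lambda=\theta^{1/3}$, \eqref{eq:domination} and \eqref{eq:balance} we conclude that
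\begin{equation}\label{eq:equal}
\sqrt n\,\mu(\cS\setminus\cE')\le C(\lambda^2+\theta/\lambda)\le Cn^{-1/24},\qquad\int_{\cE'}|N_n-X_n|\,d\mu\le C\theta .
\end{equation}

\emph{Step 4: Averaging in time.}
Let $\Xi=\sigma\sqrt n\,\one_\cE\,\Phi(R^\eps)$ and $\widehat\Xi=b\,\one_\cS\,\Phi(N_n/b)$. Both are bounded by $C\sqrt n$. On $\cE'$ we have $|\sigma\sqrt n-b|\le C$ by Lemma \ref{lem:linear}(1). Hence, by \eqref{eq:slope},
\[
|\Xi-\widehat\Xi|\le C\big(|X_n-N_n|+1+N_n/\sqrt n\big)\qquad\text{on }\cE' .
\]
Therefore \eqref{eq:small} and \eqref{eq:equal} give $\int|\Xi-\widehat\Xi|\,d\mu\le Cn^{-1/24}$.

The variable $U(\zeta)=\widehat\Xi(\zeta)-\E[\widehat\Xi(\zeta)\,|\,\F_{t_{m'}}]$ is $\F_t$-measurable. So $U(\zeta)$ and $U(\zeta')$ are orthogonal in $L^2(\Omega)$ whenever $|t-t'|\ge e^{-2m'}$, and
\[
\E\Big|\int_\Sigma\psi U\,d\zeta\Big|^2\le Cne^{-2m'} .
\]
By \eqref{eq:density},
\[
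\big|\E[\widehat\Xi\,|\,\F_{t_{m'}}]-\overline\Phi\,N_{m'}\big|\le CN_{m'}^2/\sqrt n .
\]
Since $X_m\le CKm^{3/2}$ and $\int X_m\,d\zeta\le CK$, the right-hand side has $\mu$-integral at most $Cn^{-1/8}$. Finally, \eqref{eq:start} and \eqref{eq:approx} allow us to replace $\int\psi N_{m'}\,d\zeta$ by $\int\psi\,d\eta$. This proves \eqref{eq:rate}.

\emph{Step 5: Almost sure convergence.}
Take $\Phi=1$ and $\psi\ge0$. By \eqref{eq:rate}, $\int\psi\,d\eta^\eps\to\int\psi\,d\eta$ almost surely along $\log(1/\eps_k)=k^{48}$. The function $\one_{\{v\le\eps\}}$ is monotone in $\eps$, and $\log\eps_{k+1}/\log\eps_k\to1$. So the convergence holds as $\eps\downarrow0$. It remains to let $\psi$ run through a countable set which contains $1$ and is dense among the non-negative functions in $C(\Sigma)$.
\end{proof}

\begin{corollary}\label{cor:singular}
Almost surely, $Z$ has Lebesgue measure zero, $\partial_yu=0$ on $\Sigma\setminus Z$, and $\eta$ is singular. If $\eta\ne0$, then $\partial_y^2u\notin L^1(\Sigma\times(0,1))$.
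\end{corollary}

\begin{proof}
The quantity $\sigma_0\sqrt{\log(1/\eps)}\,|Z|\le\eta^\eps(\Sigma)$ stays bounded, so $|Z|=0$. Since $\eta$ is carried by $Z$, it is singular. Near a point of $\Sigma\setminus Z$ the function $V\eta$ is smooth and even in $y$, which gives the Neumann condition.

If $\partial_y^2u$ is integrable, then the difference quotients in \eqref{eq:slope} converge in $L^1(\Sigma)$. By \eqref{eq:approx} their limit is $\eta$. Thus $\eta$ is also absolutely continuous, and so it vanishes.
\end{proof}

\section{The exact modulus of continuity}

Theorem \ref{thm:reaction} shows that the slope at scale $r$ near the contact set is typically of order $\sqrt{\log(1/r)}$. We now find its largest value. Let
\[
\omega_u(r)=\sup\big\{|u(t,\xi)-u(t,\xi')|:t\le T,\ \xi,\xi'\in\overline\dom,\ |\xi-\xi'|\le r\big\},
\]
and let $\sigma_*=\max_{\supp\eta}\sigma$, with $\sigma_*=0$ if $\eta=0$.

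\begin{theorem}\label{thm:modulus}
Suppose Assumption \ref{ass} holds. Almost surely, $u$ is Lipschitz continuous in $x$, uniformly in $(t,y)$, and
\[
\lim_{r\downarrow0}\frac{\omega_u(r)}{r\log(1/r)}=\lim_{n\to\infty}\frac1n\max_\Sigma X_n=\sqrt{\frac8\pi}\,\sigma_* .
\]
\end{theorem}

The two inequalities are proved in separate lemmas. In both, $n$ runs through the integers.

\begin{lemma}\label{lem:upper}
Almost surely, $\limsup_n n^{-1}\max_\Sigma X_n\le c_*\sigma_*$.
\end{lemma}

\begin{proof}
There is nothing to prove if $\eta=0$. By \eqref{eq:LS}, $X_n\le G_n$ on $\supp\eta$. Since $P_{e^{-n}}\phi$ is the potential of the regular measure $P_{e^{-n}}\eta$, Lemma \ref{lem:potential}(2) gives
\begin{equation}\label{eq:maxX}
\max_\Sigma X_n\le\max_{\supp\eta}G_n^+ .
\end{equation}
By \eqref{eq:Gamma}, $\Gamma_nB(\zeta)$ is the terminal value of a martingale. By \eqref{eq:q} and Lemma \ref{lem:linear}(1), its quadratic variation is
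\[
\Theta_n(\zeta)=\int_0^tq_n(t-r)^2\sigma(r,x)^2\,dr\le\tfrac2\pi\,n\,\sigma(\zeta)^2+CK .
\]
Fix $\lambda,\delta>0$. The exponential martingale inequality gives
\[
\P\Big(\Gamma_nB(\zeta)\ge\frac\lambda2\Theta_n(\zeta)+\frac{2+(d+1)\delta}\lambda\,n\Big)\le e^{-(2+(d+1)\delta)n}.
\]
Take a grid with mesh $e^{-(2+\delta)n}$ in time and $e^{-\delta n}$ in space. It has at most $Ce^{(2+d\delta)n}$ points. Almost surely, for large $n$, none of these events occurs at a grid point.

It remains to interpolate. By \eqref{eq:zmod}, moving to the nearest grid time changes $G_n$ by at most $CKe^n\chi(e^{-(2+\delta)n})=o(1)$. For fixed $t$,
\[
\|\Gamma_nB(t,x)-\Gamma_nB(t,x')\|_p\le C_p\sqrt n\,|x-x'|^\beta .
\]
By Kolmogorov's criterion, the probability that $\Gamma_nB(t,\cdot)$ oscillates by more than $1$ on some spatial cell is at most $C_p(\sqrt n\,e^{-\beta\delta n/2})^p$. For large $p$ this is summable over the grid times and over $n$. Using Lemma \ref{lem:G}, we conclude that almost surely, uniformly on $\Sigma$,
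\[
\frac{G_n}n\le\frac{\lambda\sigma^2}\pi+\frac{2+(d+1)\delta}\lambda+o(1).
\]
Insert this in \eqref{eq:maxX}, and take the infimum over rational $\lambda$ and $\delta$.
\end{proof}

For the converse, large values of $G_n$ are not enough, because they may occur far from the contact set. We first find a point at which $X$ is large at an intermediate scale, and then apply Lemma \ref{lem:track}.

\begin{lemma}\label{lem:lower}
Let $K_0\ge1$ and $R=[a,b]\times U$, where $0<a<b<T$ and $U\subseteq\T$ is a closed ball. Almost surely on the event $\{K\le K_0,\ \eta(R)>0\}$,
\[
\liminf_n\frac1n\max_\Sigma X_n\ge c_*\min_R\sigma .
\]
\end{lemma}

\begin{proof}
Constants may depend on $K_0$. We use parameters $\Lambda\ge1$, $c\in(0,1)$, $\epsilon\in(0,\frac14)$ and $\delta\in(0,1)$, chosen in this order, and then take $n$ large. Put
\[
m=\lfloor\epsilon n\rfloor,\qquad m_1=m+\lfloor cm\rfloor,\qquad L=n-m_1,\qquad h=e^{-2m}.
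\]

\emph{Step 1: Trials starting from contact points.}
Set $\tau_0=a-h$ and define the stopping times
\[
\tau_k=\inf\Big\{t\in[\tau_{k-1}+h,b]:\min_Uv(t,\cdot)=0\Big\},\qquad\inf\emptyset=\infty .
\]
The strips $[\tau_k,\tau_k+h)\times\T$, $k\ge1$, cover $Z\cap R$. By Lemma \ref{lem:potential}(1), each has mass at most $CKe^{-m}$. So on the event in the statement, $\tau_k<\infty$ for all $k\le e^{m/2}$ once $n$ is large.

On $\{\tau_k<\infty\}$, let $x_k$ be the first point of a fixed dense sequence in $U$ with $v(\tau_k,x_k)<e^{-m}$. It is $\F_{\tau_k}$-measurable and takes countably many values. Put $\hat\sigma_k=\sigma(\tau_k,x_k)$ and
\[
W^k(s)=\hat\sigma_k^{-1}\,\bar g(\tau_k,x_k)\cdot(w_{\tau_k+s}-w_{\tau_k}),\qquad s\in[0,h].
\]
Conditionally on $\F_{\tau_k}$, this is a standard Brownian motion.

By Lemma \ref{lem:linear}(1), the increment of $B(\tau_k+\cdot,x_k)-\hat\sigma_kW^k$ over $[s,s']$ has $L^p$-norm at most $C_pe^{-\beta m}|s-s'|^{1/2}$. Let $\epsilon'=\beta\epsilon/10$. By Kolmogorov's criterion and the Borel--Cantelli lemma, almost surely for large $n$ and all $k\le e^{m/2}$, the $C^{1/2-\epsilon'}$-seminorm of this process is at most $e^{-\beta m/2}$. With Lemma \ref{lem:linear}(3) we obtain, for $s,s'\in[0,h]$,
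\begin{multline}\label{eq:freeze}
\big|z(\tau_k+s,x_k)-z(\tau_k+s',x_k)-\hat\sigma_k\big(W^k(s)-W^k(s')\big)\big|\\ \le e^{-2\epsilon'n}|s-s'|^{\frac12-\epsilon'} .
\end{multline}
The right-hand side is at most $e^{-i}$ if $|s-s'|\le e^{-2i}$ and $i\le n$.

Let $s_i=h-e^{-2i}$. We say that trial $k$ \emph{succeeds} if the following two conditions hold.
\begin{enumerate}[(i)]
\item For $i=m,\dots,m_1-1$, one has $W^k(s_{i+1})-W^k(s_i)\le-\Lambda e^{-i}$, and $W^k(s')-W^k(s)\le e^{-i}$ whenever $s_i\le s\le s'\le s_{i+1}$.
\item The Brownian motion $\widetilde W(\vartheta)=e^{m_1}\big(W^k(s_{m_1}+e^{-2m_1}\vartheta)-W^k(s_{m_1})\big)$, $\vartheta\in[0,1]$, has the property in Lemma \ref{lem:thick}.
\end{enumerate}
By scaling and independence of increments, the conditional probability of success is at least $\frac12p_0^{\,m_1-m}$, where $p_0>0$ depends only on $\Lambda$. Choose $c$ such that $p_0^{\,c}\ge e^{-1/4}$. The probability that the first $\lfloor e^{m/2}\rfloor$ trials take place and all fail is then at most $(1-\frac12e^{-m/4})^{\lfloor e^{m/2}\rfloor}$, which is summable in $n$.

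So for all large $n$ some trial $k\le e^{m/2}$ succeeds. We fix it and write $x=x_k$ and $r_i=\tau_k+s_i$. The rest of the proof is deterministic.

\emph{Step 2: A large reaction at scale $m_1$.}
In this step we omit the argument $x$, and the constants $C$ and $C_2$ do not depend on $\Lambda$. By (i) and \eqref{eq:freeze}, $z$ decreases by at least $(\sigma_0\Lambda-1)e^{-i}$ from $r_i$ to $r_{i+1}$, and increases by at most $Ce^{-i}$ over any subinterval. Lemma \ref{lem:barrier}(1) therefore gives a constant $C_2\ge1$ such that
\[
v(r)\le\big(v(r_i)+z(r)-z(r_i)\big)^++C_2e^{-i-1},\qquad r\in[r_i,r_{i+1}].
\]
Suppose that $\sigma_0\Lambda-1\ge C_2$. Since $v(r_m)\le e^{-m}$, induction gives $v(r_i)\le C_2e^{-i}$, and then $v\le Ce^{-i}$ on $[r_i,r_{i+1}]$. For $r\in[r_i,r_{i+1}]$ with $m\le i\le m_1-2$, it follows that
\[
\phi(r_{m_1})-\phi(r)\ge z(r)-z(r_{m_1})-v(r)\ge(\sigma_0\Lambda/e-C)\,e^{-i}.
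\]
Here $r_{m_1}-r\le e^{-2i}$, and $\phi$ is $K_0$-Lipschitz in space. Writing $\zeta_0=(r_{m_1},x)$, we can thus fix $\Lambda$ so large that
\[
D_s\phi(\zeta_0)\ge\sqrt s\qquad\text{for all }s\in J:=[e^{2-2m_1},e^{-2-2m}].
\]
By \eqref{eq:kappa}, $\kappa_{m,m_1}(s)\ge s^{-3/2}/10$ on $J$, while $\int_{J^c}\kappa_{m,m_1}(s)\chi(s)\,ds\le C\sqrt n$. Since $X_m\ge0$, \eqref{eq:twoscales} yields
\[
X_{m_1}(\zeta_0)\ge\tfrac15(m_1-m-2)-C\sqrt n .
\]
Let $\vartheta\in[\frac12,1]$ be the point provided by (ii). Put $t=r_{m_1}+e^{-2m_1}\vartheta$ and $\zeta=(t,x)$. For large $n$ we have $\zeta\in\Sigma$ and, by \eqref{eq:Bloch},
\begin{equation}\label{eq:seed}
X_{m_1}(\zeta)\ge c\,\epsilon n/10 .
\end{equation}

\emph{Step 3: From scale $m_1$ to scale $n$.}
We claim that for $i=0,\dots,L$,
\begin{equation}\label{eq:Gincr}
G_{m_1+i}(\zeta)-G_{m_1}(\zeta)=\hat\sigma_k\,\Gamma_i\widetilde W(\vartheta)+O(\sqrt n).
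\end{equation}
By Lemma \ref{lem:G}, the left-hand side is $(\Gamma_{m_1+i}-\Gamma_{m_1})z(\zeta)+O(1)$. Let $\tilde z(r)=z(r\vee r_{m_1},x)$. The difference $z(t-s,x)-\tilde z(t-s)$ vanishes for $s\le\frac12e^{-2m_1}$ and is bounded by $C\chi(s)$. By \eqref{eq:kappa}, replacing $z$ by $\tilde z$ costs $O(\sqrt n)$. Also $\Gamma_{m_1}\tilde z(t)=O(\sqrt n)$, because $\tilde z$ oscillates by at most $C\sqrt n\,e^{-m_1}$ on $(-\infty,t]$. Finally, with $y=e^{-m_1-i}\ge e^{-n}$, scaling and \eqref{eq:freeze} give
\[
\big|\Gamma_{m_1+i}\tilde z(t)-\hat\sigma_k\Gamma_i\widetilde W(\vartheta)\big|\le\frac{e^{-2\epsilon'n}}y\int_0^\infty p_y(s)s^{\frac12-\epsilon'}ds=C_{\epsilon'}\,(e^ny)^{-2\epsilon'}\le C_{\epsilon'} .
\]
This proves \eqref{eq:Gincr}.

Take $\delta<c\,\epsilon/(20\sigma_1)$. Let $1\le i\le L$, and suppose that $X_j(\zeta)\ge n^{2/3}$ for $j=m_1,\dots,m_1+i-1$. Summing the inequality in Lemma \ref{lem:track} over these $j$, and using \eqref{eq:seed} and \eqref{eq:Gincr}, we get
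\[
X_{m_1+i}(\zeta)\ge c\,\epsilon n/10+\hat\sigma_k\Gamma_i\widetilde W(\vartheta)-C\sqrt n .
\]
By (ii), the right-hand side is at least $n^{2/3}$ for large $n$. So the estimate holds for all $i\le L$ by induction. For $i=L$ it gives
\[
X_n(\zeta)\ge\hat\sigma_k(c_*-\delta)L\ge(c_*-\delta)(1-2\epsilon)\,n\min_R\sigma .
\]
Let $\delta$ and then $\epsilon$ tend to zero along sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modulus}]
By Lemma \ref{lem:linear}(2) and \eqref{eq:translate}, $z$ is Lipschitz in $\xi$ and $V\eta$ is Lipschitz in $x$. This gives the tangential estimate. The function $\phi-P_r\phi$ is non-negative and increases with $r$, and
\[
V\eta(\cdot,y)-V\eta(\cdot,y+r)=P_y(\phi-P_r\phi).
\]
It follows that $|e^n\omega_u(e^{-n})-\max_\Sigma X_n|\le CK$ for all real $n\ge0$. By \eqref{eq:Bloch}, it suffices to find the limit of $n^{-1}\max_\Sigma X_n$ along the integers.

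The upper bound is Lemma \ref{lem:upper}. For the lower bound, apply Lemma \ref{lem:lower} to all $K_0\in\N$ and all $R$ with rational parameters. The measure $\eta$ does not charge $\{t=0\}$ or $\{t=T\}$. So every neighbourhood of a point of $\supp\eta$ at which $\sigma=\sigma_*$ contains such a set $R$ with $\eta(R)>0$. The result follows from the continuity of $\sigma$.
\end{proof}

\begin{corollary}
Almost surely on $\{\eta\ne0\}$, the contact set has Hausdorff dimension $d+1$ with respect to $\rho$, which is the dimension of $\Sigma$.
\end{corollary}

\begin{proof}
Let $r=e^{-n}$. For $s\in[r^2,2r^2]$ and $|x|\le r$ we have $k_n(s)\gamma_s(x)\ge r^{-d-1}/C$. By Theorem \ref{thm:modulus}, uniformly in $(t,x)\in\Sigma$,
\[
\eta\big([t-2r^2,t-r^2]\times\{x':|x'-x|\le r\}\big)\le Cr^{d+1}X_n(t,x)=O\big(r^{d+1}\log(1/r)\big).
\]
Choose $T'<T$ with $\eta([0,T']\times\T)>0$, and apply the mass distribution principle to the restriction of $\eta$ to this set.
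\end{proof}

\begin{remark}
The point $\zeta$ constructed in Lemma \ref{lem:lower} lies within distance $e^{-m}$ of $R$. The modulus $r\log(1/r)$ therefore cannot be improved in any neighbourhood of any point of $\supp\eta$, even when $f$, $g$ and $u_0$ are smooth.
\end{remark}

\end{document}
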